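# Poincaré's homoclinic tangle in the bounded region of the restricted three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the separatrices of Poincaré's resonant periodic orbits in the planar circular restricted three-body problem split for every sufficiently small mass ratio. This holds at every interior resonance, in an explicit range of eccentricities, and at all resonances of high order. Hence, for each Jacobi constant $C>3$ and all small mass ratios, the bounded energy component around the Sun contains a horseshoe and has no nonconstant analytic first integral. The proof uses no computer assistance.

## 1. Introduction

Use rotating coordinates $q\in\mathbb C$ with the Sun (mass $1-\mu$) at $0$ and Jupiter (mass $\mu$) at $1$. The Hamiltonian is
$$H=\tfrac12|p|^2-G-\frac{1-\mu}{r}-\frac{\mu}{|q-1|}+\mu q_1-\frac{\mu^2}2,\qquad r=|q|,\quad G=q_1p_2-q_2p_1,$$
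and $C=-2H$ is the Jacobi constant. For $C>3$ and small $\mu$ the energy is below the first Lagrange value, and the energy level has a component $M_{\mu,C}$ lying over a bounded region around the Sun.

This is the classical setting in which Poincaré [P] found homoclinic orbits to resonant periodic orbits and described their tangle. The tangle exists only if the stable and unstable manifolds do not coincide. Their distance is exponentially small in $\sqrt\mu$, so ordinary perturbation theory cannot decide this.

### Previous results

- Arioli [A] proved symbolic dynamics and positive entropy with computer assistance, for $\mu=1/2$ at one energy between the first two Lagrange values. See [WZ] for other specific parameters.
- Horseshoes are known near infinity, for every $\mu$ and large Jacobi constant [GMS]. For small $\mu$ they are also known near collisions with Jupiter when $-\sqrt8<C<3$ [BM], and near collinear Lagrange points [LMS, BGG]. None of these lies in $M_{\mu,C}$ for a fixed $C>3$.
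- Liu and Salomão [LS] obtained positive entropy between the first two Lagrange values, for small $\mu$, provided that certain separatrices do not coincide.
- Viswanath [V] constructed homoclinic points at resonances, and noted that no transverse ones had been constructed. Work on the Kirkwood gaps [FGKR, GKMR] takes transversality as a hypothesis and checks it numerically.
- Poincaré's nonintegrability theorem excludes integrals that are analytic in $\mu$. It does not exclude an integral on $M_{\mu,C}$ for a fixed $\mu$.

I know of no previous proof of splitting at a mean motion resonance for small $\mu$, or of positive entropy on $M_{\mu,C}$ in this regime.

### New results

For $\mu=0$, apart from circular and collision orbits, $M_{0,C}$ is foliated by tori of Kepler ellipses. Label a torus by its semimajor axis $a$ and by $\eta=G/\sqrt a$. Its eccentricity is $e=\sqrt{1-\eta^2}$. The labels fill
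$$\mathcal R=\{(a,\eta):\ 0<a<1,\ \ 0<|\eta|<1,\ \ C(a,\eta):=1/a+2\sqrt a\,\eta>3\}.$$
A torus is *resonant* if $\nu:=a^{3/2}=l/k$ with coprime integers $k>l\ge1$.

We say that a resonant torus *splits* if the following holds for all $(\mu,C)$ sufficiently close to $(0,C(a,\eta))$ with $\mu>0$. The periodic orbit of the torus that has a conjunction with Jupiter at aphelion continues to a hyperbolic periodic orbit with Jacobi constant $C$. This orbit has a homoclinic orbit which is transverse in the energy level and stays near the torus.

**Theorem 1.**

(a) *Every resonant torus with $\eta\ge\nu(1+e)^2$ splits.*

(b) *For each compact subset of $\mathcal R$ there is $k_0$ such that every resonant torus in it with $k\ge k_0$ splits.*

The inequality in (a) says that the body always revolves at least as fast as Jupiter. It covers, for example, direct orbits at the $3:1$ resonance with $0<e\le0.56$ and at the $2:1$ resonance with $0<e\le0.36$. It implies $C>3$: indeed $C$ increases with $\eta$, and in the case of equality $C=Q^2+2/Q$ with $Q=a(1+e)<1$.

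**Theorem 2.** *For each compact $I\subset(3,\infty)$ there is $\mu_0>0$ such that, for all $0<\mu<\mu_0$ and all $C\in I$, the component $M_{\mu,C}$ contains a collision-free hyperbolic horseshoe. In particular, the flow has positive topological entropy, and every real-analytic first integral on $M_{\mu,C}$ is constant.*

*Moreover, for each $C>3$, any open set of phase space that meets $M_{0,C}$ meets a transverse homoclinic orbit in $M_{\mu,C}$ for all sufficiently small $\mu>0$.*

**Theorem 3.** *There are $C_-<3$ and $\mu_0>0$ such that, for each $0<\mu<\mu_0$, all but finitely many levels $C\in[C_-,3.1]$ contain a horseshoe in $\{r<2/3\}$.*

For small $\mu$ this interval contains all five Lagrange values. So Theorem 3 gives unconditional positive entropy in the energy range of [LS], apart from finitely many energies.

The constants $\mu_0$ are not effective, so the theorems do not cover a prescribed mass ratio such as Jupiter's or Arioli's. We obtain no lower bound for the splitting.

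### Method

As in Lazutkin's approach (see [GL]), we follow orbits to the complex singularities of the averaged separatrix. We need no asymptotic formula for the splitting, however. The averaged potential has two logarithmic singularities on the top edge of the complex separatrix. An orbit passing within a few iterates of either one undergoes an energy jump of order one. If the separatrices coincided, the two jumps would cancel, and this would force a certain transit time to be independent of the energy. It is not.

Section 2 proves this as a general theorem. Sections 3 and 4 verify its hypotheses. The saddle point analysis there is in the spirit of Poincaré's study of the disturbing function [P, Ch. VI].

## 2. A splitting theorem

### 2.1 Statement

Fix $L>0$ and $0<\Sigma<Y$. Put $x_1=i\Sigma$, $x_2=2L+i\Sigma$, $\iota_1=i$, $\iota_2=-i$, and
$$S=\{0<\operatorname{Re}x<2L,\ 0\le\operatorname{Im}x\le Y\},\qquad \Pi=\{0<\operatorname{Re}x<L,\ 0<\operatorname{Im}x\le Y\},$$
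$$\Delta=\{0<|\delta|<\rho_0,\ -5\pi/4<\arg\delta<\pi/4\}.$$
Let $V$ be holomorphic on a connected open set $\Omega$ containing $S$, the segments $[0,x_1)$ and $[2L,x_2)$, and the sectors $x_j+\iota_j\Delta$. Assume:

**(V1)** $V(0)=0$; $V$ is real on $[0,2L]$, $[0,x_1)$ and $[L,L+iY]$; and $\operatorname{Im}V>0$ on $\Pi$.

**(V2)** $V(x_j+\iota_j\delta)=A\log\delta+B_j+O(|\delta|^{1/2})$ on $\Delta$, with $A>0$.

By reflection, $V$ is even near $0$ and $V(2L-\bar x)=\overline{V(x)}$ on $S$. Since $\operatorname{Im}V>0$ on $\Pi$, we have $V''(0)>0$, and $V$ increases strictly along the boundary path $x_1\to0\to L\to L+iY$. Thus $V\notin(-\infty,0]$ on $S$. Using the principal root, put $t(x)=\int_L^xdx/\sqrt{2V}$. This extends continuously to $(0,x_1]$ and $(2L,x_2]$. Assume also:

**(V3)** $\operatorname{Im}t(L+iY)>\operatorname{Im}t(x_1)$.

Let $h>0$ run through a sequence tending to $0$. Let $F_h(x,v)$ be holomorphic maps on open subsets of $\mathbb C^2$, real at real points, with the following two properties. Primes on variables denote their images under the map.

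**(F1)** On each compact subset of $\Omega\times\mathbb C$, the map $F_h$ is defined for small $h$, and uniformly
$$F_h(x,v)=(x,v)+h\,(v,V'(x))+o(h).$$

**(F2)** There are $M>0$, positive numbers $A_h\to A$, and holomorphic functions $x_{j,h}(y)=x_j+o(1)+O(|y|)$ on a fixed disc, with the following property. In the coordinates
$$\delta=(x-x_{j,h}(hv))/\iota_j,\qquad u=v/\iota_j,$$
the map $F_h$ is defined whenever $\delta\in\Delta$ and $|\delta|>Mh(1+|u|)$, and there, uniformly,
$$\delta'=\delta+hu+O\Big(\frac{h^2}{|\delta|}\Big),\qquad u'=u-\frac{hA_h}{\delta}\Big(1+O\Big(|\delta|^{1/2}+\frac{h^2}{|\delta|^2}\Big)\Big).$$

By (F1), $F_h$ has hyperbolic fixed points tending to $(0,0)$ and $(2L,0)$. The unstable curve of the first and the stable curve of the second are holomorphic graphs $v=\varphi_h^u(x)$ and $v=\varphi_h^s(x)$ over fixed discs about $0$ and $2L$. Both converge to $\sqrt{2V}$.

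This is standard [FS]. If $\lambda_h$ is the multiplier, the Taylor coefficients of the linearizing parametrization are found by inverting $(\lambda_h^n-DF_h)/h$ for $n\ge2$. For the unstable curve these inverses are uniformly bounded and converge, so the method of majorants applies. For the stable curve use $F_h^{-1}$. By iteration, both graphs extend analytically over any compact subinterval of $(0,2L)$.

**Theorem 4.** *Under (V1)–(V3), (F1) and (F2), we have $\varphi_h^u\not\equiv\varphi_h^s$ for all small $h$.*

### 2.2 The complex separatrix

On $(0,x_1]$ we have $\operatorname{Im}t=\theta:=\pi/(2\sqrt{V''(0)})$. On $\Pi$, $\sqrt{2V}$ lies in the open first quadrant, so $\operatorname{Im}t$ increases upwards and decreases to the right. By (V3), each level set $\{\operatorname{Im}t=\vartheta\}\subset S$ with $0\le\vartheta\le\theta$ is therefore a graph over $(0,2L)$. It is symmetric about $L$ and monotone on each half.

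For $\vartheta<\theta$ the left endpoint of this graph must be $0$. For $\vartheta=\theta$ it is $x_1$. Indeed, $\operatorname{Im}t<\theta$ on $(x_1,x_1+L]$, while $\operatorname{Im}t>\theta$ just above $x_1$, because $\operatorname{Im}V=A(\pi+\arg\delta)+o(1)$ near $x_1$.

Write $t(x_1)=-T+i\theta$, so that $T>0$ and $t(x_2)=T+i\theta$. The inverse $\gamma$ of $t$ is then continuous on $0\le\operatorname{Im}t\le\theta$. Except at $\pm T+i\theta$, it is holomorphic and solves
$$\ddot x=V'(x)\tag{1}$$
with energy $\mathcal E=\dot x^2/2-V(x)$ equal to zero.

For real $t$ put $\gamma_*(t)=\gamma(t+i\theta)$ and $\Gamma_*=(\gamma_*,\dot\gamma_*)$. This curve rises from $0$ to $x_1$, crosses $S$ to $x_2$, and descends to $2L$. Near both singularities it has $\operatorname{Re}u>0$.

On the crossing arc, $V$ stays a positive distance from $(-\infty,0]$. Hence the integral along that arc,
$$\mathcal T(\mathcal E)=\int_{x_1}^{x_2}\frac{dx}{\sqrt{2(V+\mathcal E)}},\tag{2}$$
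is holomorphic near $[0,\infty)$. Since $\mathcal T(0)=2T$ and $\mathcal T(+\infty)=0$, **it is not constant**.

### 2.3 Passing a singularity

Near $x_j$ define
$$\tau=\frac{\delta}{hu},\qquad \chi(\tau)=\tfrac12|\operatorname{Re}\tau|-\operatorname{Im}\tau,\qquad \hat{\mathcal E}=-\tfrac12u^2-A_h\log\delta-B_j .$$
For small $\rho$ and large $m$, let $\mathcal B_j$ be the set where
$$\delta\in\Delta,\quad|\delta|\le\rho,\quad|\hat{\mathcal E}|\le1,\quad\operatorname{Re}u>0,\quad\chi(\tau)\ge m .$$
The implied constants below do not depend on $\rho$, $m$ or $h$.

On $\mathcal B_j$ we have $u^2=2A_h\log(1/|\delta|)+O(1)$. So $|u|$ is large and $|\arg u|<1/100$. Also $|\tau|\ge m/2$ and $-\pi-\frac12\le\arg\delta\le\frac12$. Hence $\mathcal B_j$ is a compact subset of the region in (F2), and there
$$\frac{\delta'}{\delta}=1+\frac1\tau+O(|\tau u|^{-2}),\qquad \frac{u'}u=1-\frac{A_h}{\tau u^2}\big(1+O(|\delta|^{1/2}+|\tau u|^{-2})\big).$$
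Consequently
$$\tau'-\tau=1+O(|u|^{-2}),\tag{3}$$
$$\hat{\mathcal E}'-\hat{\mathcal E}=A_h\Big[\frac1\tau-\log\Big(1+\frac1\tau\Big)\Big]+O\big(h|u|\,|\delta|^{-1/2}+|\tau u|^{-2}\big).\tag{4}$$

Take $\rho$ so small that $|\tau'-\tau-1|\le1/10$. Along an orbit segment in $\mathcal B_j$ we then have
$$\sum|\tau_n|^{-2}=O(1/\min|\tau_n|),\qquad \operatorname{Re}(\delta_{n+1}-\delta_n)\ge h|u_n|/2\ge h.$$
If the segment lies in $|\delta|\le\rho'$, comparison with $\int_{-2\rho'}^{2\rho'}|\xi|^{-1/2}d\xi$ shows that the error terms in (4) sum to
$$O\big(\sqrt{\rho'}+1/\log(1/\rho')\big).\tag{5}$$
The main terms sum to $O(1/\min|\tau_n|)=O(1/m)$.

Now fix $\rho$ so small that the error in (V2) is at most $1/8$ for $|\delta|\le\rho$, and that, for all large $m$, $\hat{\mathcal E}$ varies by at most $1/4$ along any orbit segment in $\mathcal B_j$.

### 2.4 Admissible orbits and their limits

Choose disjoint closed intervals $I_1,I_2$ centred at $-T,T$ on which $|\gamma_*-x_j|\le\rho/2$. Call them *windows*. Choose $T_0$ so large that $\gamma(t\mp T_0)$ lies well inside the discs carrying $\varphi_h^u$ and $\varphi_h^s$, respectively, for $|\operatorname{Re}t|\le1$ and $|\operatorname{Im}t|\le\theta+1$. Put $N=\lfloor T_0/h\rfloor$.

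For a complex parameter $\zeta$, let $z_{-N}(\zeta)$ be the point of the unstable graph above $\gamma(\zeta+i\theta-T_0)$, and let $z_{n+1}=F_h(z_n)$. Call $\zeta$ *admissible* if this orbit exists for $|n|\le N$ and
$$z_n\in\mathcal B_j\ \text{ when }nh\in I_j,\qquad |z_n-\Gamma_*(nh)|\le\kappa\ \text{ otherwise}.$$
Here $\kappa>0$ is fixed so small that:

- the tube in the second condition lies in a compact subset of $\Omega\times\mathbb C$ where $V\ne0$, and it ends over the disc carrying $\varphi^s_h$;
- for small $h$, at the first and last index of each window, $|\hat{\mathcal E}|\le1/4$ and $\chi(h\tau)$ is bounded below by a positive constant.

The second property can be arranged because, at the ends of the windows, $\Gamma_*$ has zero energy and $\delta/u$ is nonzero and nearly real. It gives $|\hat{\mathcal E}|\le1/2$ throughout the windows.

**Lemma 5.** *Let $\zeta_h\to\zeta$ be admissible, with $m$ allowed to depend on $h$. Along a subsequence, the $x$-components of the orbits converge uniformly, as functions of $nh$, to a continuous curve. This curve passes through each $x_j$ at most once. Elsewhere it solves (1), and the velocities converge too. Its initial energy is zero. Let $J_j$ be the change of its energy across $I_j$.*

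*If $\min_{nh\in I_j}|\tau_n|\to\infty$, then $J_j=0$. If instead $\tau_{n(h)}\to\tau\in\mathbb C$ for indices in $I_j$, then the curve passes through $x_j$, we have $\tau_{n(h)+n}\to\tau+n$ for each integer $n$, and*
$$J_j=J(\tau):=\frac{2\pi iA}{\mathrm e^{2\pi i\tau}-1}.\tag{6}$$

*Proof.* Away from the singularities the velocities are bounded, and (F1) gives the usual convergence of Euler's scheme. In a window, $\operatorname{Re}\delta$ increases with speed at least $1$, so the time spent in $|\delta|\le\rho'$ is $O(\rho')$. This gives equicontinuity and the assertions of the first paragraph.

If $\tau_{n(h)}\to\tau$, then $|\delta|=O(h\sqrt{\log(1/|\delta|)})$ at these indices. So $\delta\to0$ and $|u|\to\infty$, and (3) gives $\tau_{n(h)+n}\to\tau+n$. In particular $\operatorname{Im}\tau<0$.

If the limit avoids $x_j$, its energy does not change in $I_j$. If it passes through $x_j$ at time $t_0$, sum (4) over $|nh-t_0|\le\epsilon$, let $h\to0$, and then let $\epsilon\to0$. By (V2) the left side tends to $J_j$, and by (5) the errors disappear. In the first case the sum of the main terms tends to $0$. In the second, by dominated convergence, it tends to
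$$A\sum_{n\in\mathbb Z}\Big[\frac1{\tau+n}-\log\Big(1+\frac1{\tau+n}\Big)\Big]=A(\pi\cot\pi\tau-i\pi)=J(\tau).\qquad\square$$

A solution of (1) with given energy that leaves or reaches $x_j$ at a given time, with $|\arg u|\le1/100$, is unique. This is because the time function $\int_0^\delta d\delta/u$ is injective on each of the convex sectors $|\arg(\pm\delta)|\le1/100$. So if $\zeta_h\to0$ and $m\to\infty$, the limit in Lemma 5 is $\gamma_*$.

We can therefore **fix** a large $m$ and a small $\epsilon>0$ such that, for small $h$, all admissible orbits with $|\zeta|\le\epsilon$ satisfy the tube inequality and $|\delta|\le\rho$ strictly. The only condition that can then be an equality is $\chi(\tau_n)\ge m$.

Let $\mathcal P_h$ be the compact set of admissible $\zeta$ with $|\zeta|\le\epsilon$. Let $\mathcal P_h^\circ$ be its subset where $|\zeta|<\epsilon$ and $\chi(\tau_n)>m$ in both windows. The set $\mathcal P_h^\circ$ is open in $\mathbb C$.

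### 2.5 Proof of Theorem 4

Suppose that $\varphi_h^u\equiv\varphi_h^s$ along a sequence $h\to0$. Put $f_h(\zeta)=\tau_{n_1}(\zeta)$, where $n_1=\lfloor-T/h\rfloor$.

**Step 1: a family of orbits on both invariant curves.** There is $c>0$ such that $|hf_h|\ge c$ on $\mathcal P_h\cap\{|\zeta|=\epsilon\}$ for small $h$. Otherwise some limit curve with $|\zeta|=\epsilon$ would reach $x_1$ at time $-T$. By uniqueness it would equal $\gamma_*$ until then, forcing $\zeta=0$. Define the convex open set
$$\mathcal C_h=\{\tau:\ \operatorname{Im}\tau<-m-2-|\operatorname{Re}\tau|,\ \ |h\tau|<c\}.$$

Choose $\zeta_0$ with $\gamma(\zeta_0+i\theta-T)=x_1+\epsilon'$, for a very small $\epsilon'>0$. Then $\operatorname{Im}\zeta_0<0$. The solution $\gamma(\zeta_0+i\theta+t)$ is regular, lies in $S$, and is close to $\gamma_*$. In both windows it has $\operatorname{Im}\delta<0$, and hence $\chi(\delta/u)>0$. At time $-T$ it has $\delta=-i\epsilon'$. By (F1), for small $h$,
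$$\zeta_0\in\mathcal P_h^\circ,\qquad f_h(\zeta_0)\in\mathcal C_h,$$
and $f_h$ is not constant near $\zeta_0$. Let $\mathcal Q_h$ be the component of $\mathcal P_h^\circ$ containing $\zeta_0$.

Evaluate $v-\varphi_h^s(x)$ at $z_N(\zeta)$. By (F1), the result is holomorphic in $\zeta$ near the segment $[-i\theta,\zeta_0]$. By our assumption it vanishes when $\zeta+i\theta$ is real and small. So it vanishes near $\zeta_0$, and therefore on $\overline{\mathcal Q_h}$. Thus every limit of orbits with $\zeta_h\in\overline{\mathcal Q_h}$ has final energy zero:
$$J_1+J_2=0.\tag{7}$$

**Step 2: $\mathcal C_h\subset f_h(\mathcal Q_h)$ for small $h$.** By the open mapping theorem and connectedness of $\mathcal C_h$, it suffices to show that $f_h(\partial\mathcal Q_h)$ misses $\mathcal C_h$. Suppose that $\zeta_h\in\partial\mathcal Q_h$ and $f_h(\zeta_h)\in\mathcal C_h$ along a subsequence. Then $\zeta_h\in\mathcal P_h$ and $|\zeta_h|<\epsilon$.

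Since $|\tau'-\tau-1|\le1/10$, throughout the first window we have
$$\chi(\tau_{n_1+n})\ge-\operatorname{Im}\tau_{n_1}-\tfrac12|\operatorname{Re}\tau_{n_1}|+0.35|n|>m+2.$$
Any finite limit $\tau$ in that window thus has $\operatorname{Im}\tau\le-m-1$. Lemma 5 gives
$$|J_1|\le\frac{2\pi A}{\mathrm e^{2\pi(m+1)}-1}.$$

As $\zeta_h\notin\mathcal P_h^\circ$, there is an index in the second window with $\chi(\tau_n)=m$. It is not the first or last index of the window. Both neighbours have $\chi\ge m$, which forces $|\operatorname{Re}\tau_n|\le2$. Along a subsequence these $\tau_n$ converge to a point with $\operatorname{Im}\tau\ge-m$. Hence
$$|J_2|\ge\frac{2\pi A}{\mathrm e^{2\pi m}+1}>|J_1|,$$
contradicting (7).

**Step 3: the contradiction.** Fix any $\tau$ with $|\operatorname{Re}\tau|<1$ and $\operatorname{Im}\tau$ very negative. By Step 2 there are $\zeta_h\in\mathcal Q_h$ with $f_h(\zeta_h)=\tau$. A limit curve has $J_1=J(\tau)\ne0$, and so $J_2\ne0$ by (7). It therefore travels from $x_1$ to $x_2$ in real time, with the small energy $J(\tau)$.

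On the way it stays in the tube and in the thin sectors at $x_1$ and $x_2$, where $|V|$ is bounded below. By Cauchy's theorem its transit time is $\mathcal T(J(\tau))$. So the holomorphic function $\mathcal T\circ J$ is real on an open set, and $\mathcal T$ is constant. This contradicts Section 2.2. $\square$

## 3. The resonant return map and its potential

### 3.1 Coordinates

We use isoenergetic elements of the kind introduced by Levi-Civita. On the level $C$ put
$$\omega=\sqrt{C-2G},\qquad \Lambda=\frac{r(|p|^2+\omega^2)}{2\omega}.$$
Then $(q,p)$ lies on a Kepler ellipse for the attracting mass $\omega\Lambda$, with $a=\Lambda/\omega$, $\eta=G/\Lambda$ and $e=\sqrt{1-\eta^2}$. Let $E$ be the eccentric anomaly measured from aphelion, and let $\varpi$ be the direction of aphelion. Writing $Z=q$ and $W=\bar q$, we have
$$Z=a(\cos E+e+i\eta\sin E)\mathrm e^{i\varpi},\qquad W=a(\cos E+e-i\eta\sin E)\mathrm e^{-i\varpi},$$
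$$r=a(1+e\cos E),\qquad ZW=r^2,\qquad q\cdot p=-\Lambda e\sin E.$$

Put $g=\varpi+\Lambda\omega^{-2}e\sin E$. Substitution in $p\cdot dq=(q\cdot p)\,d\log r+G\,d\arg q$ gives
$$p\cdot dq=\Lambda\,dE+G\,dg-d\big[\Lambda(1+G\omega^{-2})e\sin E\big].$$
So the coordinates $(E,\Lambda,g,G)$ are canonical. The energy level is the zero set of
$$r(H+C/2)=\omega\Lambda-1-\mu P,\qquad P=\frac{r}{\sqrt{1-Z}\sqrt{1-W}}-1-\frac r2(Z+W-\mu).\tag{8}$$
Solving for $\Lambda=\omega^{-1}+\mu\tilde P$ and using $E$ as time, we obtain
$$\frac{dg}{dE}=-\nu(G)-\mu\tilde P_G,\qquad\frac{dG}{dE}=\mu\tilde P_g,\qquad\nu(G)=\omega^{-3}.\tag{9}$$

From now on $a,\eta,e$ are the constants of a resonant torus $G=G_0$, with $\nu=\nu(G_0)=l/k$. Put $L=\pi/k$. Take $E_0=0$ if $k$ is odd and $E_0=\pi$ if $k$ is even. On the section $E=E_0$ use the coordinates
$$x=g+E_0-\pi+L,\qquad y=-2\pi k(\nu(G)-\nu).$$
Let $F$ be the $k$-th return map, with $2\pi l$ added to $x$. It is area preserving and is reversed by $(x,y)\mapsto(2L-x,y)$.

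Define $b$ by $\tanh b=\eta$. For $\mu=y=0$ the solution is $g=g_0-\nu E$, with $g_0\equiv x \pmod{2L}$, and
$$W=\mathrm e^{-ig_0}w(E),\qquad Z=\mathrm e^{ig_0}w(-E),\qquad w(E)=2ae\cos^2\Big(\frac{E+ib}2\Big)\mathrm e^{i\nu(E+e\sin E)}.$$
Note that $w(E+2\pi)=\mathrm e^{2\pi i\nu}w(E)$. As $k\ge2$, the term $r(Z+W)$ has zero average. Hence (9) gives
$$x'=x+y+O(\mu),\qquad y'=y+\mu V'(x)+O(\mu|y|+\mu^2),\tag{10}$$
where $V$ is a positive multiple of $U(0)-U(x)$ and
$$U(x)=\int_0^{2\pi k}\frac{r\,dE}{\sqrt{1-Z}\sqrt{1-W}}.$$
With $h=\sqrt\mu$ and $y=hv$, formula (10) has the form required in (F1).

### 3.2 A contour of steepest descent

Write $E=\xi+i(\sigma-b)$ and
$$D=-\frac{w'}w=\tan\frac{\xi+i\sigma}2-i\sqrt a\,r.$$
On the line $\xi=0$ we have $w>0$, $D=i\beta(\sigma)$ and $d\log w/d\sigma=\beta$. Putting $\tanh(\sigma/2)=\sqrt a\,\rho$, one finds
$$\beta(\sigma)=\tanh\frac\sigma2-\nu\big(1+e\cosh(\sigma-b)\big)=\nu\,\frac{C\rho-\rho^3-2}{1-a\rho^2}.$$

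At a zero of $\beta$ we have $r=\rho$. Since $C>3$, the cubic has exactly one root $r_*$ in $(0,1)$, and it is simple. Let $\sigma_*>0$ and $E_*=i(\sigma_*-b)$ correspond to it.

The part of the line $\xi=0$ where $r<1$ is an interval containing $0$ and $E_*$. On it, $w$ has its strict minimum $w_*$ at $E_*$. In particular,
$$w_*\le w(0)=a(1+e)\le r_*<1.$$
Set $\Sigma=-\log w_*$. Since $\beta$ is strictly concave for $\sigma\ge0$, we also have $\beta'>0$ on $[0,\sigma_*]$.

For fixed $\sigma\in(0,\sigma_*)$, the function
$$\alpha=\arg w=\nu\big(\xi+e\cosh(\sigma-b)\sin\xi\big)-2\arctan\Big(\tan\frac\xi2\tanh\frac\sigma2\Big)$$
is strictly concave in $\xi\in[0,\pi]$. It vanishes at $0$ with slope $-\beta>0$, and equals $(\nu-1)\pi<0$ at $\pi$. So it has exactly one zero in $(0,\pi)$. At that zero,
$$\operatorname{Im}D=-\alpha_\xi>0,\qquad \operatorname{Re}D=\sin\xi\Big[\frac1{\cos\xi+\cosh\sigma}-\nu e\sinh(\sigma-b)\Big]\ge\beta'(\sigma)\sin\xi>0.\tag{11}$$

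These zeros form an arc $\ell$ from $E_*$ to $\pi-ib$. Its tangent has the direction of $\bar D$, which lies in the open fourth quadrant. Along $\ell$, $w$ decreases from $w_*$ to $0$.

The arc $\ell$, its mirror image under $E\mapsto-\bar E$, and their translates by $2\pi\mathbb Z$ form a graph $\mathcal L=\{\operatorname{Im}E=\varsigma(\xi)\}$. For small $\epsilon_0>0$, the region
$$\mathcal N=\{|\operatorname{Im}E|\le|\varsigma(\xi)|+\epsilon_0\}$$
contains $\mathbb R$ and $\mathcal L$, and
$$r^2\notin[1,\infty)\quad\text{on }\mathcal N.\tag{12}$$
Indeed, $r$ is real only on $\mathbb R$ and on the lines $\xi\in\pi\mathbb Z$, and at those points of $\mathcal N$ we have $|r|<1$.

### 3.3 Verification of (V1) and (V3)

The Taylor coefficients of $(1-W)^{-1/2}$ are $\pi^{-1}\int_0^1\lambda^n\,d\lambda/\sqrt{\lambda(1-\lambda)}$. Using $ZW=r^2$, the coefficient of $\mathrm e^{-ing_0}$ in $U$, for $n\ge0$, is therefore
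$$\frac1\pi\int_0^1\int_0^{2\pi k}\frac{(\lambda w)^n\,r\,dE}{\sqrt{1-\lambda r^2}}\;\frac{d\lambda}{\sqrt{\lambda(1-\lambda)}}.$$
It vanishes unless $k$ divides $n$. In that case (12) lets us move the contour to $\mathcal L$, and the coefficient becomes $(2k/\pi)\int s^n\,d\mathfrak m(s)$. Here $\mathfrak m$ is the finite real measure on $(0,w_*]$ obtained by pushing forward
$$\operatorname{Re}\Big(\frac{r\,dE}{\sqrt{1-\lambda r^2}}\Big)\frac{d\lambda}{\sqrt{\lambda(1-\lambda)}},\qquad(E,\lambda)\in\ell\times(0,1),\tag{13}$$
under $s=\lambda w(E)$.

Summing the Fourier series gives, up to a positive factor that does not affect (V1) or (V3),
$$V(x)=\int\frac{1+s^k}{1-s^k}\,\frac{X}{X+d(s)}\,d\mathfrak m(s),\qquad X=1-\cos kx,\quad d(s)=\frac{(1-s^k)^2}{2s^k}.\tag{14}$$
So $V$ is holomorphic off the slits $2L\mathbb Z\pm i[\Sigma,\infty)$ and has the reality properties in (V1). On $\Pi$ we have $\operatorname{Im}X>0$ and
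$$\operatorname{Im}V=\operatorname{Im}X\int\frac{1+s^k}{1-s^k}\,\frac{d(s)}{|X+d(s)|^2}\,d\mathfrak m(s).\tag{15}$$

**Case (a).** The inequality $\eta\ge\nu(1+e)^2$ says that $\beta(b)\ge0$, that is, $\sigma_*\le b$. Thus $0<\sigma<b$ on the interior of $\ell$, so $r$ lies in the open first quadrant there.

It follows that $r^2/(1-\lambda r^2)$ lies in the upper half-plane, and that $r/\sqrt{1-\lambda r^2}$ lies in the open first quadrant. Since $dE$ lies in the fourth quadrant, $\mathfrak m$ is positive. So (V1) holds for every $Y$. On the line $\operatorname{Re}x=L$ the function $V$ is positive and bounded, so (V3) holds for large $Y$.

**Case (b).** The measure $\mathfrak m$ is defined for all $(a,\eta)\in\mathcal R$, resonant or not. The following estimates are uniform on compact subsets of $\mathcal R$.

At $E_*$ the arc $\ell$ is horizontal, $r=r_*\in(0,1)$, and $w'=0$. So by (13) there is $\epsilon>0$ such that
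$$\mathfrak m\ge0\ \text{ on }[w_*\mathrm e^{-4\epsilon},w_*],\qquad \mathfrak m([w_*\mathrm e^{-\vartheta},w_*])\gtrsim\vartheta\quad(0<\vartheta\le4\epsilon).$$
For the second bound, $E$ and $\lambda$ each contribute a factor $\sqrt\vartheta$. The total variation of $\mathfrak m$ is bounded.

Take $Y=\Sigma+\epsilon$. Then $d(s)\asymp s^{-k}$, and $|X|\le2\mathrm e^{kY}$ on $\Pi$. In the integral in (15), the part $s\ge w_*\mathrm e^{-\epsilon}$ contributes at least a constant times $\mathrm e^{-k(\Sigma+2\epsilon)}$. The negative part of $\mathfrak m$ contributes $O(\mathrm e^{-k(\Sigma+4\epsilon)})$. So (V1) holds for large $k$.

On the segment $(x_1,x_1+L)$, all the numbers $X+d(s)$ lie in the closed first quadrant, because $|\cos kx|\le\cosh k\Sigma$. So the contributions of the positive part of $\mathfrak m$ to (14) lie in one sector of angle $\pi/2$. For $s\ge w_*\mathrm e^{-1/k}$ the integrand has modulus $\gtrsim1$, while the negative part of $\mathfrak m$ contributes $O(\mathrm e^{-4k\epsilon})$. Hence $|V|\gtrsim1/k$ on this segment, and
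$$t(x_1+L)-t(x_1)=O(k^{-1/2}).$$
On the other hand, $0<V\lesssim1$ on $[x_1+L,L+iY]$, so $\operatorname{Im}t$ increases along that segment by at least a constant times $\epsilon$. This proves (V3) for large $k$.

## 4. Continuation of the return map

We now prove (F1), (F2) and (V2) for every resonant torus in $\mathcal R$, by solving (9) along complex paths in $E$. All constructions are uniform under small changes of $C$ at fixed $a$.

### 4.1 Away from the singularities

Let $\Omega_0$ be the region $|\operatorname{Re}x-L|<3L/2$, $\operatorname{Im}x>\log(a(1+e))$, with the slits $x_j+i[0,\infty)$ removed. For the unperturbed solution starting at $(x,0)$, put
$$K_Z=\{E:Z\in[1,\infty)\},\qquad K_W=\{E:W\in[1,\infty)\},\qquad\mathcal G_x=\mathbb C\setminus(K_Z\cup K_W).$$
By the argument principle, a Jordan curve in $\mathcal G_x$ encloses no point of $K_Z\cup K_W$. So the components of $\mathcal G_x$ are simply connected.

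**Lemma 6.** *For $x\in\Omega_0$, the points $E_0$ and $E_0+2\pi k$ lie in the same component of $\mathcal G_x$.*

*Proof.* Work in the topological rectangle $\mathcal N\cap\{E_0\le\xi\le E_0+2\pi k\}$. There $K_Z$ and $K_W$ are disjoint, by (12). The set $K_Z$ misses $\mathbb R$, where $|Z|<1$. The set $K_W$ misses $\mathcal L$: on $\mathcal L$ we have $W=s\,\mathrm e^{-ix+2inL}$ with $s\in[0,w_*]$ and $n\in\mathbb Z$, and $x$ is not on a slit.

So no component of the compact set $K_Z\cup K_W$ in the rectangle joins its top to its bottom. Hence the complement contains a path from the left side to the right side.

By the choice of $E_0$, on these two sides $Z$ and $W$ are nonnegative multiples of $-\mathrm e^{\pm i(x-L)}$. Since $|\operatorname{Re}x-L|<\pi$, both sides lie in $\mathcal G_x$. $\square$

Along such a path, (8) is holomorphic with the principal square roots. Solving (9) along it defines a holomorphic germ of $F$ at $(x,y,\mu)=(x,0,0)$. The germ does not depend on the path, and germs at nearby points agree. So $F$ extends to a neighbourhood of $\Omega_0\times\{(0,0)\}$. By the identity theorem, (10) holds there, locally uniformly.

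### 4.2 Near a singularity

For $x=x_j$, the set $K_W$ meets $\mathcal L$ in the rectangle at exactly one point $\hat E\in E_*+2\pi\mathbb Z$. It contains the whole vertical crosscut of $\mathcal N$ through $\hat E$.

Near $\hat E$ write $W=\mathrm e^{-z^2}$, with a local coordinate $z$ satisfying $z'(\hat E)>0$. In a small disc $|z|\le z_0$, the set $K_W$ is the imaginary diameter and $K_Z$ is absent.

Apply the proof of Lemma 6 to $K_Z\cup(K_W\setminus\{|z|<z_0\})$. The resulting path must meet the crosscut, so it enters the disc. Cutting it at its first and last visits, we obtain two *outer paths* in $\mathcal G_{x_j}$: one from $E_0$ to $z=-z_0$, and one from $z=z_0$ to $E_0+2\pi k$.

For $(x,y)$ near $(x_j,0)$, the Morse lemma with a parameter gives, on the unperturbed solution,
$$W=\mathrm e^{-\varepsilon-z^2},\qquad\varepsilon=i(x-x_j(y)),\qquad z=z(E,y),$$
where $x_j(y)$ is holomorphic and $x_j(0)=x_j$. Define $\delta$ as in (F2), so that $\varepsilon=\mp\delta$. For $\delta\in\Delta$, the argument $\vartheta$ of $\varepsilon$, normalized to vanish below $x_j(y)$, satisfies $|\vartheta|<5\pi/4$.

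Join the two outer paths by the diameter $\mathrm e^{i\vartheta/2}[-z_0,z_0]$ and two circular arcs of angle $|\vartheta|/2$. On the diameter,
$$\varepsilon+z^2=\mathrm e^{i\vartheta}(|\varepsilon|+|z|^2).$$
Continue the square roots along this path. For $|\vartheta|<\pi$ it avoids $W\in[1,\infty)$, so it gives the same map as Section 4.1. For the remaining $\vartheta$ it continues that map across the slit. Thus (F1) holds on
$$\Omega=\{x\in\Omega_0:\ 0<\operatorname{Re}x<2L\ \text{ or }\ \operatorname{Im}x<\Sigma\}\cup\bigcup_j(x_j+\iota_j\Delta).$$

Now suppose that $|\delta|>M(h+|y|)$, with $M$ large. Let $\varrho=|1-W|$ along the unperturbed solution. Then $\varrho\asymp|\delta|+|z|^2$ on the diameter, and $\varrho\asymp1$ on the rest of the path. Hence
$$\int\varrho^{-n}|dE|\lesssim|\delta|^{1/2-n}\qquad(n>1/2).\tag{16}$$

Within a small multiple of $\varrho$ of the unperturbed values of $(\Lambda,g,G)$, the function $P$ is holomorphic and $O(\varrho^{-1/2})$. Since $\mu\varrho^{-3/2}=O(h^{1/2})$, equation (8) can be solved for $\Lambda$ there by contraction. Put $P_0=\omega^{-1}P|_{\Lambda=1/\omega,\,\mu=0}$. Cauchy's estimates for derivatives in $(g,G)$ give
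$$\partial\tilde P=O(\varrho^{-3/2}),\qquad\partial^2\tilde P=O(\varrho^{-5/2}),\qquad\partial(\tilde P-P_0)=O(\mu\varrho^{-3}).$$

By (9) and (16), as long as the solution stays in this neighbourhood, it differs from the unperturbed one by $O(\mu/|\delta|)=O(|\delta|/M^2)$. For large $M$ it therefore stays there along the whole path. We conclude that
$$x'=x+y+O(\mu/|\delta|),\qquad G'-G=\mu\int\partial_gP_0\,dE+O(\mu^2/|\delta|^3),\tag{17}$$
where the integral is taken on the unperturbed solution.

We have $\partial_g(1-W)^{-1/2}=-\frac i2W(1-W)^{-3/2}$, and $Z=r_*^2$ at the singular point. So on the diameter,
$$\partial_gP_0\,dE=-\frac i2\,\frac{c_*+O(|z|+|\delta|)}{(\varepsilon+z^2)^{3/2}}\,dz,\qquad c_*=\frac{\sqrt a\,r_*}{z'(\hat E)\sqrt{1-r_*^2}}>0.$$
The integral of $(\varepsilon+z^2)^{-3/2}$ over the diameter is $2/\varepsilon+O(1)$. Hence
$$\int\partial_gP_0\,dE=-\frac{c_*}{x-x_j(y)}+O(|\delta|^{-1/2}).$$

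Put $A=2\pi k\,\nu'(G_0)\,c_*>0$, which is the same for $j=1,2$. Then (17) gives
$$y'-y=\frac{\mu A}{x-x_j(y)}\Big(1+O\Big(|\delta|^{1/2}+\frac{\mu}{|\delta|^2}\Big)\Big).$$
Since $y=hv$ and $\iota_j^2=-1$, this formula and (17) are (F2). Setting $y=0$ and letting $\mu\to0$ gives $V'(x)=A/(x-x_j)+O(|x-x_j|^{-1/2})$. Integration gives (V2).

## 5. Proofs of the main theorems

### Proof of Theorem 1

Take any sequence $(\mu,C)\to(0,C(a,\eta))$ with $\mu>0$. For each term, centre the coordinates at the resonant value of $G$ on the level $C$. By Sections 3 and 4 the rescaled maps satisfy the hypotheses of Theorem 4. The variation of $C$ is absorbed by the $o(h)$ in (F1), and by $A_h$ and $x_{j,h}$ in (F2). Hence $\varphi^u\not\equiv\varphi^s$ for all $(\mu,C)$ close to $(0,C(a,\eta))$ with $\mu>0$.

Reversibility gives $\varphi^s(x)=\varphi^u(2L-x)$. So $\varphi^u-\varphi^s$ is odd about $L$, and it vanishes there to a finite odd order $n$. The $k$ saddles $p_j$ of $F$ near $(2jL,0)$ form one orbit of the first return map, because $l$ and $k$ are coprime. Thus $W^u(p_j)$ crosses $W^s(p_{j+1})$ with order $n$ for every $j$.

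Such a crossing produces transverse ones; we recall the classical argument (compare [CR]). By Moser's normal form [M1], there are analytic coordinates near $p_1$ in which
$$F(\xi,\upsilon)=\big(\xi/\lambda(\xi\upsilon),\ \upsilon\lambda(\xi\upsilon)\big),\qquad\lambda(0)>1.$$
An arc of $W^u(p_0)$ crosses the $\xi$-axis at some $\xi_0\neq0$, and an arc of $W^s(p_2)$ crosses the $\upsilon$-axis at some $\upsilon_0\ne0$. Since $n$ is odd, both arcs are analytically parametrized by $s^{1/n}$, where $s=\xi\upsilon/(\xi_0\upsilon_0)$ is invariant under $F$.

The $N$-th iterate of the first arc meets the second where
$$N\log\lambda(\xi_0\upsilon_0s)+\log s=\psi(s^{1/n}),$$
with $\psi$ analytic and independent of $N$. For large $N$ this equation has an exponentially small positive root. The root is simple, because $1/s$ dominates the other terms in the derivative. The intersection is therefore transverse. It is a homoclinic orbit of the flow, and it stays in $|y|=O(\sqrt\mu)$. $\square$

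### Proof of Theorem 2

A transverse homoclinic orbit yields a compact hyperbolic set on which an iterate of the return map is conjugate to the full shift on two symbols. It also excludes nonconstant real-analytic first integrals [M2, Ch. III].

On each level curve $C(a,\eta)=C$ in $\mathcal R$, the tori given by Theorem 1(b) are dense. Each of them serves for an open interval of Jacobi constants, so compactness of $I$ gives the first assertion.

As $k\to\infty$, the resonant periodic orbit becomes dense in its torus. So any open set meeting $M_{0,C}$ meets the periodic orbit of a torus that splits. For small $\mu$ it then meets the continued orbit, and hence its homoclinic orbits. $\square$

### Proof of Theorem 3

Let $0.28\le a\le0.3$ and $3\le C\le3.1$. Then $-0.55<\eta<-0.2$, so $b<0$, and the real orbits lie in $r<0.6$. The arc $\ell$ extends continuously to $C=3$, where $\sigma_*$ is a double zero of $\beta$ and $r_*=1$. Since $b<0$, we have $|r|\le r_*\le1$ on $\ell$.

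We first show that the density (13) is positive near $E_*$, uniformly as $C\downarrow3$. As $\alpha$ is harmonic and odd in $\xi$,
$$\alpha=-\beta\xi+\beta''\xi^3/6+O(\xi^5),$$
and $\beta''\le-\nu e<0$. So on $\ell$ near $E_*$,
$$|\beta|\sim|\beta''|\xi^2/6,\qquad\operatorname{Im}D\sim|\beta''|\xi^2/3.$$
Concavity gives $\beta'^2\ge(2-o(1))|\beta''\beta|$. By (11), $\operatorname{Im}D/\operatorname{Re}D\le1/\sqrt3+o(1)$, that is, $|\arg dE|\le\pi/6+o(1)$. Also $\arg r=o(1)$ and $|\arg\sqrt{1-\lambda r^2}|\le\pi/4$. These angles add up to less than $\pi/2$, which proves the claim.

On $\ell\times[0,1]$, the factor $1-\lambda r^2$ vanishes only when $C=3$, $E=E_*$ and $\lambda=1$. So there is $\epsilon>0$ such that, uniformly for $3<C\le3.1$:

- the negative part of $\mathfrak m$ has bounded mass and is supported in $s\le w_*\mathrm e^{-4\epsilon}$;
- $\mathfrak m([w_*\mathrm e^{-\epsilon},w_*])$ is bounded below by a positive constant.

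Fix a resonant $a$ in this range with $k$ large. By (14), for real $x$,
$$\frac{V'(x)}{k\sin kx}=\int\frac{1+s^k}{1-s^k}\,\frac{d(s)}{(X+d(s))^2}\,d\mathfrak m(s)$$
is bounded below by a positive constant, uniformly for $3<C\le3.1$. The left side is continuous through $C=3$, since the real orbits stay away from Jupiter. So it is positive on $[C_-,3.1]$ for some $C_-<3$.

Consequently, for each small $\mu$, the saddles and the graphs $\varphi^u,\varphi^s$ exist for all $C\in[C_-,3.1]$, and they depend real-analytically on $C$. By Theorem 4 the graphs differ at $C=3.1$. So they coincide for only finitely many $C$ in this compact interval. For every other $C$, the crossing argument in the proof of Theorem 1 gives a transverse homoclinic orbit, and hence a horseshoe in $\{r<2/3\}$. $\square$
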